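\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\nn}{\mathfrak n}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\title{Time-periodic vortex patches in lakes of arbitrary topography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct time-periodic vortex patches for the lake equation with no symmetry assumption on the depth $b$ or on the shore. Every regular boundary curve of a region $\{b>h\}$ is followed for all times by a patch of size $\e$, for all small $\e$ outside a set whose measure vanishes to any prescribed order. The curve may be a closed isobath, a vertical wall, or a cycle made of both, and no twist or spectral condition is required. In particular, such solutions exist in every smooth bounded lake with vertical walls and in every bounded lake whose depth vanishes on the shore. We also obtain time-periodic vortex rings for the three-dimensional Euler equations in every smooth bounded axisymmetric container. The proof combines an isoenergetic reduction, a monotonicity property of the spectrum, and a Nash--Moser scheme with complex rotation numbers.
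\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Points of interest}
The subject of this paper is the lake equation
\begin{equation}\label{LE}
\partial_tv+v\cdot\nabla v+\nabla p=0,\qquad \dv(bv)=0,
\end{equation}
for the horizontal velocity $v$ of a fluid in a basin $\U\subset\R^2$ with depth $b>0$ and impermeable shore. In terms of $\omega=\operatorname{curl}v$ and $\nabla^\perp=(-\partial_2,\partial_1)$, it reads
\begin{equation}\label{LV}
\partial_t\Big(\frac\omega b\Big)+v\cdot\nabla\Big(\frac\omega b\Big)=0,\qquad bv=-\nabla^\perp\psi,\qquad L_b\psi:=-\dv\Big(\frac{\nabla\psi}b\Big)=\omega .
\end{equation}
Constant depth gives the planar Euler equations, and $b(x)=x_1$ gives the axisymmetric Euler equations without swirl. For the Cauchy problem we refer to \cite{LOT,BM,LNP}. A \emph{patch} is a weak solution of the form $\omega(t)=b\mathbf 1_{D(t)}$.

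Hmidi, Houamed, Roulley and Zerguine \cite{HHRZ} found time-periodic patches when $\U=\R^2$ and $b$ is radial, positive and constant near infinity. Like those of Burbea \cite{Bu} for the Euler equations, their patches rotate rigidly and bifurcate from radial steady states, so the symmetry is essential to the construction. They also ask whether periodic solutions exist when the depth is allowed to vanish. Without symmetry there is no rotating frame in which the problem becomes stationary, and small divisors appear.

A natural candidate for a periodic motion in a general lake is a small vortex. Richardson \cite{Ri} predicted that a vortex of size $\e$ drifts along the isobaths, that is, the level lines of $b$, with a speed proportional to $|\log\e|$. Dekeyser and Van Schaftingen \cite{DS} and Hientzsch, Lacave and Miot \cite{HLM} proved this law on bounded intervals of the drift time; see also \cite{Me}. These results cover a bounded number of turns around a closed isobath.

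For the Euler equations, KAM methods have produced non-rigid patches which last forever. Quasi-periodic ones were built near ellipses in \cite{BHM}, and periodic ones near the leapfrogging quartet in \cite{HHM} and near translating dipoles in \cite{FHM}. Two works are closest to ours. Hassainia, Hmidi and Roulley \cite{HHR} desingularize most periodic orbits of a point vortex in a simply connected domain of constant depth, under a twist condition on the period and a condition on a monodromy matrix. Garc\'ia, Hassainia and Hmidi \cite{GHH} construct periodic leapfrogging vortex rings in the whole space, where $b=x_1$. To our knowledge, no non-stationary periodic patch was known over a non-constant bottom in a lake without a continuous symmetry.

\subsection{Main results}
\subsubsection*{Conditions on the lake}
We assume that $b\in C^\infty(\U)$ is positive, and that one of the following holds.
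\begin{itemize}
\item (Bounded lake) The set $\U$ is a bounded domain whose complement has finitely many components, and $b$ is bounded. The stream function is the variational solution which vanishes on the outer shore and is constant, with zero circulation, on each island.
\item (Whole plane) We have $\U=\R^2$, $b$ is constant outside a compact set, and $v$ vanishes at infinity.
\end{itemize}
A point of $\partial\U$ is a \emph{wall point} if, near it, $\U$ lies on one side of a smooth curve and $b$ is smooth and positive up to this curve. Nothing is assumed on the rest of the shore, where the depth may vanish.

Let $h>0$. A \emph{regular contour of level $h$} is a compact connected component $\Gamma$ of the boundary of $\{x\in\U:b(x)>h\}$ such that
\begin{itemize}
\item $\nabla b\ne0$ on $\Gamma\cap\U$;
\item the points of $\Gamma\cap\partial\U$ are wall points, and at those where $b=h$ the derivative of $b$ along the wall is not zero.
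\end{itemize}
Thus $\Gamma$ is a Jordan curve made of finitely many arcs of the isobath $\{b=h\}$ and of the wall, which meet transversally. Either type of arc may be absent.

Near the diagonal, the Green function of $L_b$ has the form $-\frac1{2\pi}A(x,y)\log|x-y|+S(x,y)$ with $A,S$ smooth; see Proposition \ref{prop:green}. The motion of the vortex will be governed by
\begin{equation}\label{W}
W_\e(x)=\frac\pi4\,b(x)\Big(|\log\e|+\frac12\log b(x)+\frac14\Big)+\frac{\pi^2}2S(x,x).
\end{equation}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a regular contour of level $h$, let $0<\alpha<h/\max_\Gamma b$, and let $m\ge1$. There are $\e_*>0$ and a measurable set $\mathcal E\subset(0,\e_*)$ with
$$|(0,\e)\setminus\mathcal E|\le\e^m\qquad\text{for all }\e\le\e_*,$$
such that, for every $\e\in\mathcal E$, the lake equation has a time-periodic solution $\omega(t)=b\mathbf 1_{D(t)}$ with the following properties.
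\begin{enumerate}
\item We have $\int_{D(t)}b=\pi\e^2$. The boundary $\partial D(t)$ is a $C^\infty$ curve depending smoothly on $t$. There is a point $X(t)$ such that $\e^{-1}\sqrt{b(X(t))}\,(\partial D(t)-X(t))$ is $O(\e^\alpha)$-close to the unit circle in $C^2$.
\item In one period, $X(t)$ runs once around a smooth Jordan curve $\Gamma_\e$ on which $W_\e=\frac\pi4h|\log\e|$, and
\begin{equation}\label{law}
\dot X=-\big(1+O(\e^\alpha)\big)\frac{\e^2}{\pi b(X)}\nabla^\perp W_\e(X).
\end{equation}
\item The curves $\Gamma_\e$ converge to $\Gamma$ in the Hausdorff distance. Near the wall, the distance from $x\in\Gamma_\e$ to the wall is comparable to $\e^{1-h/b(x)}$.
\end{enumerate}
\end{thm}

\begin{rem}
Away from the wall, \eqref{law} becomes $\dot X\sim-\frac14\e^2|\log\e|\,\nabla^\perp\log b$. This is Richardson's law for the circulation $\pi\e^2$, now valid for all times. Along the wall the vortex is carried by its image, and its speed changes by powers of $\e$ during one period.
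\end{rem}

By Sard's theorem, regular contours are abundant. This gives two unconditional statements.

\begin{cor}\label{cor:lakes}
Non-stationary time-periodic patches with smooth boundary exist
\begin{enumerate}
\item in every smooth bounded domain, for every depth which is smooth and positive up to the boundary;
\item in every bounded lake whose depth tends to zero on the shore, at any rate;
\item in the plane, for every smooth positive non-constant depth which is constant near infinity.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:3D}
In every smooth bounded axisymmetric domain of $\R^3$, the Euler equations have non-stationary time-periodic solutions without swirl whose vorticity is a thin ring. More precisely, let $\U$ be the meridian section and $r$ the distance to the axis. For almost every $h\in(0,\sup_\U r)$, each boundary curve of $\U\cap\{r>h\}$ is followed by such rings in the sense of Theorem \ref{thm:main}.
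\end{cor}

In a ball, for instance, the ring crosses the container at almost constant radius, expands along the wall, returns along it, contracts, and starts again.

\subsubsection*{Comments on the assumptions}
Corollary \ref{cor:lakes} removes the radial symmetry required in \cite{HHRZ} and allows the depth to vanish on the shore. It asks for more regularity, since $b\in C^2$ is enough in \cite{HHRZ}. The set of excluded sizes comes from resonances between the orbital motion and the Kelvin waves on the boundary of the patch. We do not decide what happens at these sizes, and we make no claim about stability.

\subsection{Challenges and roadmap of the proof}
Three features distinguish the problem from the desingularization of an orbit of point vortices. There is no limiting point vortex system, because the path and its speed depend on $\e$. The path approaches the wall at a distance which is a variable power of $\e$. Finally, the Hilbert transform in the linearized equation has a variable coefficient.

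In Section \ref{sec:green} we show that $\Gamma_\e$ is uniformly smooth at a suitable local scale. We also prove the key monotonicity: along each piece of $\Gamma_\e$, the number of turns made by the core of the vortex increases as $\e$ decreases. This replaces a twist condition.

In Section \ref{sec:contour} we fix the energy and use the position along $\Gamma_\e$ as time. This classical isoenergetic reduction removes the degenerate translation mode, so no monodromy condition arises. We then construct approximate solutions to arbitrary order, after which any fixed negative power of $\e$ can be lost in the estimates.

In Section \ref{sec:spectral} we invert the linearized operator. At high frequencies we conjugate it to constant coefficients, in the manner of \cite{IPT,BBM}. At low frequencies we use the monotonicity to move the eigenvalues of a Hermitian matrix, as in \cite{BB}. Following an idea of Arnold \cite{Ar}, we give the rotation number a small imaginary part, so that only finitely many non-resonance conditions are needed at each step.

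Section \ref{sec:proof} contains a Nash--Moser scheme with approximate inverses \cite{Ze}. It is run separately for each $\e$, and the dependence on $\e$ is recovered afterwards from the equation.

\medskip
Throughout, $\Lambda=|\log\e|$, $W=W_\e$, $\T=\R/2\pi\Z$ and $\R^2\simeq\mathbb C$. We write $f\approx g$ if $f/g$ lies between two positive constants. The $L^2(\T)$ product is $\langle\cdot,\cdot\rangle$, and $\langle f\rangle$ is the mean of a function $f$ over all its variables. For integers we set $\langle j\rangle=\max(1,|j|)$ and $\langle l,j\rangle=\max(1,|l|,|j|)$. The operator $|\partial_\theta|^{-1}$ is the multiplier $1/|j|$, set to zero at $j=0$, and $\Pi$ is the projection on the modes $|j|\ge2$ in $\theta$.

\section{On the Green function and the path of the vortex}\label{sec:green}

\subsection{Structure of the kernel}
Fix a regular contour $\Gamma$. Let $0<\delta\le1$ be a smooth function on a neighborhood of $\Gamma$ in $\U$ which equals the distance to the wall near $\Gamma\cap\partial\U$ and is bounded below away from this set. The next proposition is proved in Appendix \ref{app}. It refines, for smooth depth, the decompositions used in \cite{DS,Me,HHRZ}.

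\begin{prop}\label{prop:green}
The stream function is $\psi(x)=\int G(x,y)\omega(y)\,dy$, and near the diagonal
$$G(x,y)=-\frac1{2\pi}A(x,y)\log|x-y|+S(x,y),$$
where $A,S$ are smooth and symmetric and $A(x,x)=b(x)$. Near $\Gamma$, the function $A$ is smooth up to the wall and, for $|x-y|\le c\,\delta(x)$,
$$|\nabla^kS(x,y)|\le C_k\delta(x)^{-k}\quad(k\ge1),\qquad \Big|\nabla^k\Big(S(x,x)-\frac{b}{2\pi}\log\delta\Big)\Big|\le C_k\big(1+\delta^{\frac12-k}\big)\quad(k\ge0).$$
\end{prop}

\subsection{The path and its dependence on the size}
The relevant local length scale is
$$\lambda=(\Lambda+\delta^{-1})^{-1}.$$
We work on an interval $\Lambda\in I=[\Lambda_0,\Lambda_0+1]$ with $\Lambda_0$ large, and set $\e_0=e^{-\Lambda_0}$.

\begin{lem}\label{lem:path}
Near $\Gamma$, the set $\{W=\frac\pi4h\Lambda\}$ is a smooth Jordan curve $\Gamma_\e$ which converges to $\Gamma$ as $\e\to0$. On it,
$$\delta\approx\e^{1-h/b},\qquad|\nabla W|\approx\lambda^{-1}.$$
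Moreover, there are $\ell\in[2\pi,C\e_0^{-2}]$ and parametrizations $X(\cdot,\Lambda):\R/\ell\Z\to\Gamma_\e$, $\Lambda\in I$, with $(\partial_sX)^\perp\cdot\nabla W>0$, such that:
\begin{enumerate}
\item $|\partial_sX|\approx\lambda(X)$, and every derivative of $X$ in $(s,\Lambda)$ is $O(\lambda(X))$;
\item the function $v_*=\dfrac{\pi b(X)^2|\partial_sX|}{2\e^2|\nabla W(X)|}$ satisfies, uniformly in $s$,
\begin{equation}\label{mono}
\partial_\Lambda\log v_*=1+\frac h{b(X)}+o(1).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{prop:green},
$$\Phi:=\tfrac4\pi W-h\Lambda=(b-h)\Lambda+b\log\delta+\rho,\qquad|\nabla^k\rho|\le C_k(1+\delta^{\frac12-k}),$$
with $\rho$ independent of $\Lambda$. In particular $|\nabla^k\Phi|\le C_k\lambda^{-k}$ for $k\ge1$, and $\delta\approx\e^{1-h/b}$ on $\{\Phi=0\}$.

Let $\Gamma_1=\Gamma\cap\{b=h\}$ and $\Gamma_2=\Gamma\cap\partial\U$. By transversality there is a smooth vector field $Y$ with $Yb>0$ on $\Gamma_1$ and $Y\delta>0$ on $\Gamma_2$. Its orbit segments $|t|\le t_0$ issued from $\Gamma$ fill a neighborhood of $\Gamma$, and each meets $\Gamma$ once. At a zero of $\Phi$ in this neighborhood,
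$$Y\Phi=\Big(\frac{h\Lambda}b+O(1)\Big)Yb+\frac{b\,Y\delta}\delta+O(\delta^{-1/2}).$$
Near $\Gamma_1\cap\Gamma_2$ both main terms are positive. Near the rest of $\Gamma_1$, $\delta$ is bounded below and the first term dominates. Near the rest of $\Gamma_2$, $b-h$ is bounded below, so $\delta$ is at most a positive power of $\e$ and the second term dominates. Hence $Y\Phi\approx\lambda^{-1}$ on $\{\Phi=0\}$.

On each segment, $\Phi>0$ at $t=t_0$ when $\Lambda$ is large. Going backwards, either the segment reaches the wall, where $\Phi\to-\infty$, or it reaches $t=-t_0$ with $b\le h-c$, where $\Phi<0$. So each segment contains exactly one zero of $\Phi$, and these zeros form a smooth Jordan curve $\Gamma_\e$. The same argument with a smaller $t_0$ gives the convergence to $\Gamma$.

Parametrize $\Gamma_{\e_0}$ by arclength for the metric $|dx|/\lambda$. In a disc of radius $c\lambda$ centered on it, the curve is a single arc of length $O(\lambda)$. Since $\lambda\ge\e_0$ there, the total length $\ell$ is $O(\e_0^{-2})$. It is large because $\lambda\le1/\Lambda$. Extend the parametrization to $\Lambda\in I$ by
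$$\partial_\Lambda X=\xi(X,\Lambda),\qquad\xi=-\frac{b-h}{Y\Phi}\,Y .$$
This flow moves points along the orbits of $Y$ and preserves $\Phi$, because $\partial_\Lambda\Phi=b-h$. The derivatives of $\xi$, of $\lambda$ and of $\lambda\nabla^\perp\Phi/|\nabla\Phi|$, of order $k$ in $x$ and of any order in $\Lambda$, are $O(\lambda^{1-k})$ near $\Gamma_\e$. Gronwall's lemma then gives (1).

The area element is $|\partial_sX|\,|\nabla\Phi|^{-1}ds\,d\Phi$ and $\Phi$ is preserved. Liouville's formula therefore gives $\partial_\Lambda\log(|\partial_sX|/|\nabla\Phi|)=\dv\xi$, whence
$$\partial_\Lambda\log v_*=2+\dv\xi+O(\lambda),\qquad\dv\xi=(b-h)\frac{Y^2\Phi}{(Y\Phi)^2}+O(\lambda).$$
If $\delta\ge\Lambda^{-2}$, then $b-h=O(\Lambda^{-1}\log\Lambda)$ and $\dv\xi=o(1)$. If $\delta<\Lambda^{-2}$, then $Y\Phi\sim b\,Y\delta/\delta$ and $Y^2\Phi\sim-b(Y\delta)^2/\delta^2$. In both cases $\dv\xi=-(1-h/b)+o(1)$, which proves (2).
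\end{proof}

The small parameter of the problem is the function
$$\sigma(s,\Lambda)=\frac{\e}{\lambda(X(s,\Lambda))}.$$
By Lemma \ref{lem:path}, $\e\le\sigma\le\e^\alpha$ for small $\e$, and all derivatives of $\sigma$ are $O(\sigma)$.

\section{Contour dynamics}\label{sec:contour}

A function of $(s,\Lambda)$, and possibly of further variables in a fixed compact set, is called \emph{uniformly smooth} if it and each of its derivatives are bounded independently of $\Lambda_0$.

\subsection{The contour equation}
Let $y_1\mapsto x(y_1)$ parametrize $\Gamma_\e$, with the orientation of $X$ and with $\sqrt b\,|x'|=1$. Let $J(y_1,t)$ be the Jacobian of $(y_1,t)\mapsto x(y_1)+t\,x'(y_1)^\perp$, and replace $t$ by $y_2=\int_0^tbJ\,dt'$. This defines coordinates $x=\Xi(y)$ such that
$$b\det D\Xi=1,\qquad\sqrt b\,D\Xi\ \text{ is a rotation on }\{y_2=0\}.$$
In these coordinates the fluid moves by $\dot y=-\nabla_y^\perp\psi$. Define $y_1(s)$ by $x(y_1(s))=X(s)$, and set
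$$\Xi_s(y)=\Xi\big((y_1(s),0)+y\big),\qquad \mathsf c=y_1'(s)/\lambda(X)\approx1 .$$
By Lemma \ref{lem:path}, $\mathsf c$ and $\lambda^{-1}(\Xi_s(\lambda\zeta)-X)$, $|\zeta|\le c$, are uniformly smooth, where $\lambda=\lambda(X)$.

For a small function $r(\theta)$ with zero mean, let $D_r$ be the domain bounded by $\mathbf z(\theta)=R(\theta)e^{\ii\theta}$, where $R=\sqrt{1+2r}$. Its area is $\pi$. We look for the patch in the form $\Xi_s(\e D_r)$. Put
$$G_s(z,z')=G(\Xi_s(\e z),\Xi_s(\e z')),\qquad\hat\psi(z)=\int_{D_r}G_s(z,z')\,dz',$$
$$H(s,r)=\frac12\int_{D_r}\hat\psi\,dz,\qquad P(r)=\int_{D_r}z_2\,dz .$$
The gradients in $r$ are $\nabla H=\hat\psi\circ\mathbf z$ and $\nabla P=R\sin\theta$.

\begin{lem}[Contour equation]\label{lem:contour}
Let $r(s,\theta)$ and $\kappa(s)>0$ be smooth, $\ell$-periodic in $s$, and satisfy
\begin{equation}\label{CE}
\frac{\sigma\kappa}{\mathsf c}\,\partial_sr=\partial_\theta(\nabla H-\kappa\nabla P).
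\end{equation}
If $\dot s=\sigma\kappa/\mathsf c$, then $D(t)=\Xi_{s(t)}(\e D_{r(s(t),\cdot)})$ is a time-periodic patch.
\end{lem}

\begin{proof}
The stream function is $\e^2\hat\psi$, and $\frac d{dt}y_1(s(t))=\e\kappa$. In the variable $z$, particles therefore move by $\dot z=-\nabla^\perp(\hat\psi-\kappa z_2)$. The boundary of $D_r$ moves with the fluid if and only if
$$\partial_tr=\dot z_1\,\partial_\theta\mathbf z_2-\dot z_2\,\partial_\theta\mathbf z_1=\partial_\theta\big[(\hat\psi-\kappa z_2)\circ\mathbf z\big],$$
which is \eqref{CE}.
\end{proof}

\subsection{Regularity analysis}
Consider maps which depend on $(s,\Lambda)$ and send functions of $\theta$ to scalars, to functions of $\theta$, or to functions of $(\theta,\theta')$. We call such a map \emph{regular} if it is obtained by finitely many of the following operations:
\begin{itemize}
\item substitution into a uniformly smooth function;
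\item the linear operations $\partial_\theta$, $\Pi$, evaluation at $\theta$ or $\theta'$, restriction to the diagonal, and the difference quotient $f\mapsto\frac{f(\theta)-f(\theta')}{e^{\ii\theta}-e^{\ii\theta'}}$;
\item integration in $\theta'$ against $1$ or $\log|e^{\ii\theta}-e^{\ii\theta'}|$, or in an auxiliary variable $t\in[0,1]$ against an integrable weight;
\item solution of a scalar equation whose derivative in the unknown is bounded below.
\end{itemize}
The linear operations lose at most one derivative in $C^k$; for the logarithmic integral, substitute $\theta'=\theta+t$. By the usual product, composition and inversion estimates \cite{Ham}, regular maps and their differentials satisfy tame estimates on bounded sets of a fixed low norm. The loss of derivatives does not depend on the order of the norm, and the constants do not depend on $\Lambda_0$. The class is stable under Taylor's formula. We write $\OO(\sigma^n)$ for $\sigma^n$ times a uniformly smooth function or a regular map.

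Let
$$E(r)=-\frac1{4\pi}\iint_{D_r\times D_r}\log|z-z'|\,dz\,dz'.$$
Then $E(0)=\pi/16$ and, on functions with zero mean,
\begin{equation}\label{E}
\nabla E(0)=0,\qquad E''(0)=-\tfrac12\big(1-|\partial_\theta|^{-1}\big).
\end{equation}
Indeed, the logarithmic potential of the unit disc has radial derivative $-\frac12$ on the circle, and convolution with $-\frac1{2\pi}\log|1-e^{\ii\theta}|$ is $\frac12|\partial_\theta|^{-1}$.

\begin{lem}\label{lem:energy}
For $r$ small in $C^2$ and of zero mean,
$$H(s,r)=\tfrac\pi4h\Lambda+b(X)\big(E(r)-E(0)\big)+\sigma H_1(s,r),$$
where $E$, $H_1$ and their gradients are regular. With $w=\lambda|\nabla W(X)|/\sqrt{b(X)}\approx1$, we have
\begin{equation}\label{H1}
H_1(s,0)=\OO(\sigma),\qquad\langle\nabla H_1(s,0),\sin\theta\rangle=w+\OO(\sigma).
\end{equation}
\end{lem}

\begin{proof}
Let $Z(z)=(\Xi_s(\e z)-X)/(\e\,\partial_1\Xi_s(0))$, the quotient being taken in $\mathbb C$. Since $|\partial_1\Xi_s(0)|=b(X)^{-1/2}$ and $\e\Lambda=\OO(\sigma)$, Proposition \ref{prop:green} gives
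\begin{equation}\label{Gs}
G_s(z,z')=\mathfrak c-\frac1{2\pi}\mathcal A(z,z')\log|Z(z)-Z(z')|+\sigma\mathcal S(z,z').
\end{equation}
Here $\mathcal A=b(X)+\OO(\sigma)$, $Z=z+\OO(\sigma)$, $\mathcal S$ is uniformly smooth, $\mathcal A$ and $\mathcal S$ are symmetric, and
$$\mathfrak c=\frac{b(X)}{2\pi}\Big(\Lambda+\frac12\log b(X)\Big)+S(X,X).$$
The constant $\mathfrak c$ contributes $\frac{\pi^2}2\mathfrak c=W(X)-b(X)E(0)$ to $H$ and nothing to its derivatives in $r$. We omit it from $\hat\psi$ from now on.

After the change of variables $\zeta=Z(z)$, area integrals become boundary integrals through
$$\int_{\Omega}f(\zeta')\log|\zeta-\zeta'|\,d\zeta'=\oint_{\partial\Omega}(\zeta'-\zeta)\cdot\mathbf n\int_0^1f\big(\zeta+t(\zeta'-\zeta)\big)\log\big(t|\zeta-\zeta'|\big)\,t\,dt\,|d\zeta'| .$$
For two boundary points,
\begin{equation}\label{Q}
\log|Z(\mathbf z(\theta))-Z(\mathbf z(\theta'))|=\log|e^{\ii\theta}-e^{\ii\theta'}|+\log|Q(\theta,\theta')|,
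\end{equation}
where the difference quotient $Q$ of $Z\circ\mathbf z$ is close to $1$. Hence $\hat\psi\circ\mathbf z$ is regular, and so is $(\nabla\hat\psi)\circ\mathbf z$ after an integration by parts. Interpolating linearly between $(\mathcal A,Z,\sigma\mathcal S)$ and $(b(X),z,0)$ yields the expansion of $H$.

To prove \eqref{H1}, let $\mathsf e(\zeta)$ be the energy $H$ of the disc of radius $\e$ centered at $y=\lambda\zeta$ in the chart $\Xi_s$. With $B$ the unit disc,
$$\mathsf e(\zeta)=\frac12\iint_{B\times B}\Big[\Big(\frac{\Lambda A}{2\pi}+S\Big)(x,x')-\frac{A(x,x')}{2\pi}\log|M(z-z')|\Big]dz\,dz'.$$
Here $x=\Xi_s(\lambda(\zeta+\sigma z))$, $x'=\Xi_s(\lambda(\zeta+\sigma z'))$, and $M$ is the mean of $D\Xi_s$ on the corresponding segment. Regard $\sigma$ as an independent variable in this formula. Then $\mathsf e$ is even in $\sigma$, and its derivatives in $(\zeta,\sigma)$ are uniformly smooth. At $\sigma=0$ the matrix $M$ is constant. Its singular values satisfy $\mu_1\mu_2=1/b$ and $\mu_1-\mu_2=O(\zeta_2)$, and
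$$\iint_{B\times B}\log|M(z-z')|\,dz\,dz'=\pi^2\Big(\log\frac{\mu_1+\mu_2}2-\frac14\Big)=-\pi^2\Big(\frac12\log b+\frac14\Big)+O(\zeta_2^2).$$
Thus $\mathsf e(\zeta)=W(\Xi_s(\lambda\zeta))+\zeta_2^2\,\OO(1)+\OO(\sigma^2)$. We have $H(s,0)=\mathsf e(0)$. The variation $\sin\theta$ of $r=0$ is a vertical translation, so $\langle\nabla H(s,0),\sin\theta\rangle=\sigma\,\partial_{\zeta_2}\mathsf e(0)$. This gives \eqref{H1}.
\end{proof}

\subsection{Elimination of the translation mode}
We take
$$r=p\sin\theta+u,\qquad u=\Pi u,$$
and determine the scalars $p$ and $\kappa$ at each $s$ by
\begin{equation}\label{constraints}
H(s,r)=\tfrac\pi4h\Lambda,\qquad\langle\nabla H-\kappa\nabla P,\sin\theta\rangle=0 .
\end{equation}
Write $p=\sigma\tilde p$ and $u=\sigma\tilde u$, with $\tilde u$ in a fixed bounded set. By Lemma \ref{lem:energy} and \eqref{E}, the first equation divided by $\sigma^2$ is
$$w\tilde p-\frac{b(X)}4\big\langle(1-|\partial_\theta|^{-1})\tilde u,\tilde u\big\rangle+\langle\nabla H_1(s,0),\tilde u\rangle+\sigma^{-1}H_1(s,0)+\OO(\sigma)=0 .$$
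It defines $\tilde p$ as a regular function of $\tilde u$. Since $E''(0)\sin\theta=0$, the second equation gives
\begin{equation}\label{kappa}
\kappa=\sigma\big(w/\pi+\OO(\sigma)\big)>0 .
\end{equation}
From here on, the symbol $\OO$ refers to regular maps of $\tilde u$. Define
$$\N(s,u)=\frac{\mathsf c}\sigma\,\Pi\big(\nabla P-\kappa^{-1}\nabla H\big).$$
Since $\pi\mathsf c\,b(X)/(2w)=\sigma^2v_*$, the function $v_0=\sigma^2v_*\approx1$ is uniformly smooth, and
\begin{equation}\label{Nexp}
\sigma\N(s,\sigma\tilde u)=f_0+v_0\big(1-|\partial_\theta|^{-1}\big)\tilde u+\OO(\sigma),
\end{equation}
where $f_0=\Pi f_0$ is uniformly smooth and independent of $\tilde u$.

\begin{prop}\label{prop:reduced}
Every periodic solution of
\begin{equation}\label{RE}
\partial_su+\partial_\theta\N(s,u)=0
\end{equation}
gives a solution of \eqref{CE}. The differential $\N'(u)$ is symmetric on the range of $\Pi$, and
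\begin{equation}\label{Nprime}
\N'(u)\rho=\Pi(V\rho+\mathcal K\rho),\qquad\mathcal K\rho=\frac1{2\pi}\int_0^{2\pi}\big(\mathbf a\log|e^{\ii\theta}-e^{\ii\theta'}|+\mathbf s\big)\rho(\theta')\,d\theta'.
\end{equation}
The functions $\mathbf a$ and $\mathbf s$ are real and symmetric in $(\theta,\theta')$, and
\begin{equation}\label{coeff}
V=v_*(1+\OO(\sigma)),\qquad\mathbf a=v_*(2+\OO(\sigma)),\qquad\mathbf s=v_*\,\OO(\sigma).
\end{equation}
\end{prop}

\begin{proof}
Let $\mathfrak e$ be the left side of \eqref{CE} minus its right side. It has zero mean, $\Pi\mathfrak e=0$ by \eqref{RE}, and $\langle\mathfrak e,\cos\theta\rangle=0$ by \eqref{constraints}. Hence $\mathfrak e=\mathfrak e_1(s)\sin\theta$. Changing $s$ translates the patch in $y_1$, and the corresponding variation of $r$ is $\frac{\mathsf c}\sigma\partial_\theta\nabla P$. Thus the partial derivative of $H$ in $s$ is $\frac{\mathsf c}\sigma\langle\nabla H,\partial_\theta\nabla P\rangle$. Differentiating the first constraint in $s$, we find
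$$0=\kappa\langle\nabla H,\partial_\theta\nabla P\rangle+\big\langle\nabla H,\mathfrak e+\partial_\theta(\nabla H-\kappa\nabla P)\big\rangle=\mathfrak e_1\langle\nabla H,\sin\theta\rangle .$$
The last factor equals $\kappa\langle\nabla P,\sin\theta\rangle\ne0$, so $\mathfrak e=0$.

Next, $\tau=\nabla_up=-\Pi\nabla H/\langle\nabla H,\sin\theta\rangle$ is regular, and $\N$ is $\mathsf c/\sigma$ times the gradient of $u\mapsto P(p(u)\sin\theta+u)$. Differentiating this function and the constraint twice, and eliminating $p''$, we obtain
$$\N'(u)=\frac{\mathsf c}{\sigma\kappa}\,\iota^*(\kappa P''-H'')\,\iota,\qquad\iota\rho=\rho+\langle\tau,\rho\rangle\sin\theta .$$
Moreover,
$$(\kappa P''-H'')\rho=\frac{\kappa\sin\theta-e^{\ii\theta}\cdot\nabla\hat\psi(\mathbf z)}R\,\rho-\int_0^{2\pi}\big(G_s(\mathbf z(\theta),\mathbf z(\theta'))-\mathfrak c\big)\rho(\theta')\,d\theta'.$$
By \eqref{Gs} and \eqref{Q}, this has the form $V+\mathcal K$ and equals $\frac12b(X)(1-|\partial_\theta|^{-1})$ up to coefficients $\OO(\sigma)$. The terms containing $\tau$ have finite rank and smooth kernels. These kernels are $\OO(\sigma)$ because $1-|\partial_\theta|^{-1}$ annihilates $\sin\theta$, and we include them in $\mathbf s$. Finally, $\mathsf c/(\sigma\kappa)=2v_*(1+\OO(\sigma))/b(X)$ by \eqref{kappa}.
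\end{proof}

\subsection{Approximate solutions}
We solve \eqref{RE} together with the equation which straightens the transport field $\partial_s+V\partial_\theta$. The unknown is $U=(u,g,\nu)$, where $\nu\in\R$ and $g(s,\vartheta)$ is periodic with $\langle g\rangle=0$. With $\Theta=\vartheta+g$, set
$$F(U)=(F_1,F_2)=\Big(\partial_su+\partial_\theta\N(s,u),\ \ \partial_s\Theta+\nu\,\partial_\vartheta\Theta-V(s,\Theta)\Big),\qquad\beta(U)=\tfrac12\big\langle\mathbf a(s,\Theta,\Theta)\big\rangle .$$

We now rescale $s$ so that its period is $2\pi$. This multiplies $\N$, $V$, $\mathbf a$, $\mathbf s$ and $v_*$ by $\ell/2\pi$, which does not depend on $\Lambda$, and we keep the same letters. The symbol $\OO$ and uniform smoothness still refer to the original variable. Let $\|\cdot\|_k$ be the Sobolev norm in all the angles, defined with the weight $\langle l,j\rangle^k$ on $\T^2$. Put
$$\|U\|_k=\|u\|_k+\|g\|_k+|\nu|,\qquad\nn_k=1+\|U\|_k,\qquad\gamma=\e_0^m .$$
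The accuracy of the approximation is measured by an integer $N$, which will be chosen last. We write $f\lesssim f'$ if $f\le C\e_0^{-M}f'$, where $M$ may depend on $m$ and on the order of the norms \emph{but not on $N$}. The constant $C$ and the required smallness of $\e_0$ may depend on $N$.

\begin{prop}\label{prop:approx}
For every $N$ there is $U_0=(u_0,g_0,\nu_0)$, smooth in $\Lambda\in I$, such that $u_0=\OO(\sigma)$, $|\partial_\vartheta g_0|\le C\sigma$ and, for all $k$,
$$\|U_0\|_k+\|\partial_\Lambda U_0\|_k\lesssim1,\qquad\|F(U_0)\|_k+\|\partial_\Lambda[F(U_0)]\|_k\lesssim\e_0^N .$$
Let $\beta_0=\beta(U_0)$, and let $\nu_*$ be the value of $\langle v_*\rangle$ at $\Lambda_0$. Then $\nu_*\to\infty$ as $\e_0\to0$, $\nu_0\approx\beta_0\approx\nu_*$, and
\begin{equation}\label{slope}
|\partial_\Lambda(j\nu_0-\epsilon\beta_0)|\ge c|j|\nu_*\qquad\text{for }\ \epsilon\in\{0,1\},\ \ |j|\ge1+\epsilon .
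\end{equation}
\end{prop}

\begin{proof}
We compute in the original variable $s$. Equation \eqref{RE} is $\sigma\partial_s(\sigma\tilde u)+\partial_\theta(\sigma\N)=0$. The operator $v_0\partial_\theta(1-|\partial_\theta|^{-1})$ is invertible on the range of $\Pi$. By \eqref{Nexp}, $\tilde u=-v_0^{-1}(1-|\partial_\theta|^{-1})^{-1}f_0$ leaves a residual $\OO(\sigma)$. Given a residual $\OO(\sigma^n)$, we subtract from $\tilde u$ its preimage under this operator, and the new residual is $\OO(\sigma^{n+1})$. We stop at some $n>N/\alpha$ and set $u_0=\sigma\tilde u$.

At $u_0$ we have $\sigma^2V=v_0+\OO(\sigma)$. We look for $\tilde g=\OO(\sigma)$, with zero mean in $\vartheta$, and $\mathsf v(s)=v_0+\OO(\sigma)$ such that
$$\sigma^2\partial_s\tilde g+\mathsf v\,(1+\partial_\vartheta\tilde g)-\sigma^2V(s,\vartheta+\tilde g)=\OO(\sigma^n).$$
The pair $(0,v_0)$ works for $n=1$. If the residual is $f=\OO(\sigma^n)$, we add the solution $(\hat g,\hat{\mathsf v})$ of $v_0\partial_\vartheta\hat g+\hat{\mathsf v}=-f$. The new residual is $\OO(\sigma^{n+1})$, because $\mathsf v-v_0$, $\partial_\vartheta\tilde g$ and $\sigma^2\partial_\theta V$ are $\OO(\sigma)$. Again we stop at $n>N/\alpha$. Set
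$$\nu_0=\langle\sigma^{-2}\mathsf v\rangle,\qquad\varrho'=\sigma^{-2}\mathsf v-\nu_0,\quad\langle\varrho\rangle=0,\qquad g_0(s,\vartheta)=\varrho(s)+\tilde g(s,\vartheta+\varrho(s)).$$
Then $F_2(U_0)$ is $\sigma^{-2}$ times the last residual, evaluated at $(s,\vartheta+\varrho(s))$. Each derivative costs at most a fixed negative power of $\e_0$, also after rescaling $s$. This gives the norm estimates.

By \eqref{coeff}, both $\nu_0$ and $\beta_0$ have the form $\langle v_*(1+\OO(\sigma))\rangle$. Hence
$$\partial_\Lambda(j\nu_0-\epsilon\beta_0)=(j-\epsilon)\langle\partial_\Lambda v_*\rangle+o(1)\,|j|\langle v_*\rangle,$$
and \eqref{slope} follows from \eqref{mono}.
\end{proof}

In what follows, $d$ is a fixed large integer which covers the finitely many losses of derivatives met below. It depends neither on $k$ nor on $N$. We only consider $U$ with $\|U-U_0\|_{5d}\le\e_0^2$. Then $\frac12\le\partial_\vartheta\Theta\le2$ and $\nn_{5d}\lesssim1$. The tame estimates for regular maps and for compositions give, for all $k$,
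\begin{equation}\label{tame}
\|F(U)\|_k+\|V\|_k+\|\mathbf a\|_k+\|\mathbf s\|_k\lesssim\nn_{k+d},\qquad\|V'(u)\hat u\|_k\lesssim\|\hat u\|_{k+d}+\nn_{k+d}\|\hat u\|_d .
\end{equation}
They also show that, for $k\le3d$, the first and second differentials of $F$, $V$, $\mathbf a$, $\mathbf s$ and $\beta$ with respect to $(\Lambda,U)$ have norm $\lesssim1$ from $H^{k+d}$ to $H^k$.

\section{Spectral analysis}\label{sec:spectral}

For $\eta>0$ we say that $(\nu,\beta,\eta)$ is \emph{non-resonant} if
\begin{equation}\label{NR}
|l+(\nu+\ii\eta)j-\epsilon\beta|\ge\gamma|j|^{-3/2}\qquad\text{for all }\ l\in\Z,\ \ \epsilon\in\{0,1\},\ \ |j|\ge1+\epsilon .
\end{equation}
Put $\DD_\eta=\partial_s+(\nu+\ii\eta)\partial_\vartheta$. By \eqref{NR} with $\epsilon=0$, $\|\DD_\eta^{-1}f\|_k\lesssim\|f\|_{k+2}$ on functions with zero mean. Define a complex coefficient $V_\eta$ by
$$V_\eta(s,\Theta)=\partial_s\Theta+(\nu+\ii\eta)\partial_\vartheta\Theta,\qquad\text{so that}\qquad(V_\eta-V)(s,\Theta)=F_2+\ii\eta\,\partial_\vartheta\Theta .$$
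On the range of $\Pi$, we replace the linearization of \eqref{RE} by
$$\mathcal L_\eta=\partial_s+\partial_\theta\Pi(V_\eta+\mathcal K).$$

\subsection{High frequencies}

\begin{lem}\label{lem:high}
There is $M'$, independent of $N$, such that the following holds. If $0<\eta\le\e_0^{M'}$ and $(\nu,\beta(U),\eta)$ is non-resonant, then for all smooth $\rho=\Pi\rho$ and all integers $k\ge1$,
\begin{equation}\label{high}
\|\rho\|_k\lesssim\|\mathcal L_\eta\rho\|_{k+3}+\nn_{k+d}\big(\|\mathcal L_\eta\rho\|_0+\|\rho\|_0\big).
\end{equation}
\end{lem}

\begin{proof}
We consider operators $\mathcal R(s)$ acting in $\vartheta$. Let $\mathcal R(l,j,j')$ be the $l$-th Fourier coefficient in $s$ of the matrix entry $(j,j')$. We say that $\mathcal R$ has order $n$ if, for all $k$,
$$|\mathcal R(l,j,j')|\lesssim\nn_{k+d}\,\langle j\rangle^n\langle l,j-j'\rangle^{-k}.$$
Since $\langle j\rangle/\langle j'\rangle\le2\langle j-j'\rangle$, orders add under composition and are unchanged by conjugation with powers of $\langle\partial_\vartheta\rangle$. By Young's inequality,
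\begin{equation}\label{action}
\|\langle\partial_\vartheta\rangle^{-n}\mathcal R\rho\|_k\lesssim\|\rho\|_k+\nn_{k+d}\|\rho\|_0\qquad(k\ge0).
\end{equation}
Let $f(s,\vartheta)$ and $c(s,\vartheta,\vartheta')$ have $H^k$ norms $\lesssim\nn_{k+d}$. Multiplication by $f$ has order $0$. Expanding $c$ in Fourier series shows that the kernel $c\cdot K(\vartheta-\vartheta')$ has order $n$ if $\widehat K(j)=O(\langle j\rangle^n)$. Let $P_+$ and $P_-$ be the projections on $j>0$ and $j\le0$. The commutators $[P_\pm,f]$ have order $-2$, since their entries vanish unless $|j|\le|j-j'|$.

\emph{Step 1: the transport term.} Let $\mathcal T\rho=\partial_\vartheta\Theta\cdot\rho(s,\Theta)$. The operators $\mathcal T^{\pm1}$ satisfy \eqref{action} with $n=0$ and integer $k$. The definition of $V_\eta$ gives
$$\mathcal T\big(\partial_s+\partial_\theta(V_\eta\,\cdot)\big)\mathcal T^{-1}=\DD_\eta .$$
Moreover $\mathcal T\partial_\theta\mathcal K\mathcal T^{-1}=\partial_\vartheta\widetilde{\mathcal K}$, where the kernel of $\widetilde{\mathcal K}$ is that of $\mathcal K$ evaluated at $(\Theta(s,\vartheta),\Theta(s,\vartheta'))$. It equals
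$$\frac1{2\pi}\,\mathbf a\big(s,\Theta(s,\vartheta),\Theta(s,\vartheta')\big)\log|e^{\ii\vartheta}-e^{\ii\vartheta'}|+\text{a smooth kernel}.$$
The operator $(1-\Pi)\partial_\theta(V_\eta+\mathcal K)$ also has a smooth kernel. All these kernels obey tame bounds.

Put $a(s,\vartheta)=\mathbf a(s,\Theta,\Theta)$. By symmetry, the amplitude above differs from $\frac12(a(s,\vartheta)+a(s,\vartheta'))$ by $|e^{\ii\vartheta}-e^{\ii\vartheta'}|^2$ times a smooth function. The Fourier coefficients of $|1-e^{\ii t}|^2\log|1-e^{\ii t}|$ are $O(\langle j\rangle^{-3})$. Therefore, on $\mathcal T\rho$,
$$\mathcal T\mathcal L_\eta\mathcal T^{-1}=\DD_\eta-\tfrac14\partial_\vartheta\big(a|\partial_\vartheta|^{-1}+|\partial_\vartheta|^{-1}a\big)+\text{order }(-2).$$

\emph{Step 2: the term of order $-1$.} Let $\tilde\rho=\langle\partial_\vartheta\rangle^{-1/2}\mathcal T\rho$ and $\tilde f=\langle\partial_\vartheta\rangle^{-1/2}\mathcal T\mathcal L_\eta\rho$. After this conjugation, the entries of the middle term for $jj'\ne0$ are
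$$-\frac\ii4\sgn(j)\Big(\sqrt{\tfrac{|j|}{|j'|}}+\sqrt{\tfrac{|j'|}{|j|}}\Big)\hat a(l,j-j')=-\frac\ii2\sgn(j)\,\hat a(l,j-j')\Big(1+O\Big(\frac{\langle j-j'\rangle^3}{\langle j\rangle^2}\Big)\Big).$$
The entries with $jj'=0$ form an operator of order $-2$. Applying $P_\pm$, we get
$$\big(\DD_\eta\mp\tfrac\ii2a\big)P_\pm\tilde\rho=P_\pm\tilde f+\mathcal R_\pm\tilde\rho,\qquad\mathcal R_\pm\text{ of order }-2 .$$

\emph{Step 3: the term of order $0$.} Since $\beta=\frac12\langle a\rangle$, we can set $\phi=\DD_\eta^{-1}(\frac12a-\beta)$, and $\|\phi\|_k\lesssim\nn_{k+d}$. As $a$ is real, $\DD_\eta(\phi-\bar\phi)=-2\ii\eta\,\partial_\vartheta\bar\phi$. Thus $|\operatorname{Im}\phi|\lesssim\eta$, and we choose $M'$ so that $|\operatorname{Im}\phi|\le1$. Then $\|e^{\pm\ii\phi}\|_k\lesssim\nn_{k+d}$. The functions $\rho_\pm=e^{\mp\ii\phi}P_\pm\tilde\rho$ satisfy
\begin{equation}\label{diag}
(\DD_\eta\mp\ii\beta)\rho_\pm=e^{\mp\ii\phi}\big(P_\pm\tilde f+\mathcal R_\pm\tilde\rho\big).
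\end{equation}

\emph{Step 4: the small divisors.} For all $(l,j)\in\Z^2$,
$$\langle l,j\rangle^{1/2}\lesssim1+\langle j\rangle^2\,|l+(\nu+\ii\eta)j\mp\beta| .$$
This is clear if $|l|\ge2(1+|\nu|+|\beta|)\langle j\rangle$. Otherwise $\langle l,j\rangle\lesssim\langle j\rangle$, and the bound is trivial for $|j|\le1$ and follows from \eqref{NR}, applied to $\pm(l,j)$, for $|j|\ge2$. Hence
$$\|\rho_\pm\|_k\lesssim\|\langle\partial_\vartheta\rangle^2(\DD_\eta\mp\ii\beta)\rho_\pm\|_{k-\frac12}+\|\rho_\pm\|_{k-\frac12}.$$
By \eqref{diag}, \eqref{action} and $\tilde\rho=e^{\ii\phi}\rho_++e^{-\ii\phi}\rho_-$, we obtain
$$\|\tilde\rho\|_k\lesssim\|\tilde f\|_{k+2}+\|\tilde\rho\|_{k-\frac12}+\nn_{k+d}\big(\|\tilde f\|_0+\|\tilde\rho\|_0\big).$$
The middle term is absorbed using $\|\tilde\rho\|_{k-1/2}\le t\|\tilde\rho\|_k+C_kt^{1-2k}\|\tilde\rho\|_0$, with $t$ a small multiple of a power of $\e_0$. We apply the result with $k+1$ in place of $k$ and return to $\rho$. This gives \eqref{high}.
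\end{proof}

\subsection{Low frequencies}

\begin{lem}\label{lem:low}
There is $M_0\ge2$, independent of $N$, such that for $N\ge M_0$ the following holds for all $\Lambda$ in a closed set $I_0\subset I$ with $|I\setminus I_0|\le18\gamma$. If
\begin{equation}\label{hyp}
\|U-U_0\|_{5d}\le\e_0^{M_0},\qquad0<\eta\le\e_0^{M_0},\qquad(\nu,\beta(U),\eta)\text{ is non-resonant},
\end{equation}
then $\mathcal L_\eta$ is bijective on the smooth complex functions in the range of $\Pi$, and
\begin{equation}\label{Linv}
\|\mathcal L_\eta^{-1}f\|_k\lesssim\|f\|_{k+3}+\nn_{k+d}\|f\|_6 .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal H=\partial_\theta^{-1}\partial_s+\N'(u_0)$, which is symmetric on the range of $\Pi$ in $L^2(\T^2)$. By \eqref{Nprime} and \eqref{coeff},
$$\N'(u_0)=v_*\big(1-|\partial_\theta|^{-1}+\sigma\mathcal B\big),$$
where $\mathcal B(s)$ and $\partial_\Lambda\mathcal B(s)$ are uniformly bounded on $L^2(\T)$. On the range of $\Pi$ we have $1-|\partial_\theta|^{-1}\ge\frac12$. Therefore \eqref{mono} gives
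$$\partial_\Lambda\mathcal H\ge\tfrac14v_*\ge1 .$$

Let $J=\e_0^{-M_1}$, with $M_1$ to be chosen. Let $\Pi_J$ be the projection on the modes with $|j|\ge2$ and $\langle l,j\rangle\le J$. The Hermitian matrix $\Pi_J\mathcal H\Pi_J$ has size at most $9J^2$. By the min--max principle, each of its ordered eigenvalues increases with $\Lambda$ at rate at least $1$. Let $I_0$ be the set of $\Lambda$ for which no eigenvalue lies in $(-\gamma J^{-2},\gamma J^{-2})$. Then $|I\setminus I_0|\le18\gamma$.

Let $\Lambda\in I_0$. Since $\Pi_J$ commutes with $\partial_\theta^{-1}\partial_s$, and $\N'(u_0)$ has norm $\lesssim1$ on $L^2$,
$$\|\rho\|_0\lesssim J^2\big(\|\mathcal H\rho\|_0+\|(1-\Pi_J)\rho\|_0\big).$$
Under \eqref{hyp} we have $\|F(U)\|_d\lesssim\e_0^{M_0}$, and so $\|(\partial_\theta\mathcal H-\mathcal L_\eta)\rho\|_0\lesssim\e_0^{M_0}\|\rho\|_1$. Using \eqref{high} with $k=3$, we find
$$\|\rho\|_0\lesssim J^2\|\mathcal L_\eta\rho\|_0+\big(J^2\e_0^{M_0}+J^{-1}\big)\big(\|\mathcal L_\eta\rho\|_6+\|\rho\|_0\big).$$
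The implicit power of $\e_0$ does not depend on $M_1$, $M_0$ or $N$. We choose first $M_1$ and then $M_0\ge M'$ so large that the last term is absorbed. This gives $\|\rho\|_0\lesssim\|\mathcal L_\eta\rho\|_6$. Together with \eqref{high}, it proves injectivity and the estimate \eqref{Linv}.

Finally, $\mathcal L_\eta\Pi+\partial_s(1-\Pi)$ differs from $\mathcal T^{-1}\DD_\eta\mathcal T$ by an operator which is bounded on every $H^k$. Since $\eta>0$, $\DD_\eta$ is elliptic of index zero. The block $\partial_s(1-\Pi)$ has index zero too. Thus $\mathcal L_\eta:H^{k+1}\to H^k$ is Fredholm of index zero and its kernel consists of smooth functions. It is therefore bijective for every $k$.
\end{proof}

\subsection{An approximate inverse for the full system}

\begin{prop}\label{prop:inverse}
Let $\Lambda\in I_0$ and assume \eqref{hyp}. There is a linear bijection $\mathbb L$, from the smooth complex triples $\hat U=(\hat u,\hat g,\hat\nu)$ with $\hat u=\Pi\hat u$ and $\langle\hat g\rangle=0$ onto the smooth pairs $f=(f_1,f_2)$ with $f_1=\Pi f_1$, such that
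\begin{align}
\|\mathbb L^{-1}f\|_k&\lesssim\|f\|_{k+d}+\nn_{k+d}\|f\|_d&&(k\ge0),\label{L1}\\
\|(\mathbb L-F'(U))\hat U\|_k&\lesssim\big(\eta+\|F(U)\|_{k+d}\big)\|\hat U\|_{k+d}&&(k\le2d).\label{L2}
\end{align}
\end{prop}

\begin{proof}
Write $\hat g=\chi\,\partial_\vartheta\Theta$. Differentiating $F_2$ in $\vartheta$ and in $U$, we find
$$F_2'(U)\hat U=\partial_\vartheta\Theta\,\big(\partial_s\chi+\nu\partial_\vartheta\chi+\hat\nu\big)+\chi\,\partial_\vartheta F_2-(V'(u)\hat u)(s,\Theta).$$
We set
$$\mathbb L\hat U=\Big(\mathcal L_\eta\hat u,\ \ \partial_\vartheta\Theta\,(\DD_\eta\chi+\hat\nu)-(V'(u)\hat u)(s,\Theta)\Big).$$
Then \eqref{L2} follows from the formula for $V_\eta-V$. The system $\mathbb L\hat U=f$ is triangular. Lemma \ref{lem:low} determines $\hat u$. The second equation, divided by $\partial_\vartheta\Theta$, determines $\hat\nu$ through its mean, and then $\chi$ up to a constant. This constant is fixed by $\langle\chi\,\partial_\vartheta\Theta\rangle=0$, because $\langle\partial_\vartheta\Theta\rangle=1$. Estimate \eqref{L1} follows from \eqref{Linv} and \eqref{tame}.
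\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The iteration}
Let $k_1=220d$ and $K_0=\e_0^{-M_2}$. Here $M_2>M_0$ is so large that every implicit constant below which involves only norms of order at most $k_1$ is at most $K_0$, for $\e_0$ small. This choice does not depend on $N$, so we may now fix $N\ge101dM_2$. Set
$$K_n=K_0^{(5/4)^n},\qquad\eta_n=K_n^{-50d},\qquad J_n=(\gamma/\eta_n)^{2/5},\qquad J_{-1}=0 .$$
Let $\mathsf S_n$ be the Fourier truncation to $\langle l,j\rangle\le K_n$, acting as the identity on the component $\nu$.

Fix $\Lambda\in I_0$ and start from $U_0$. Suppose that $U_n=(u_n,g_n,\nu_n)$ has been constructed, and let $\beta_n=\beta(U_n)$. We say that $\Lambda$ \emph{passes the $n$-th test} if
\begin{equation}\label{test}
|l+j\nu_n-\epsilon\beta_n|\ge2\gamma|j|^{-3/2}\quad\text{for all } l\in\Z,\ \epsilon\in\{0,1\},\ |j|\ge1+\epsilon,\ J_{n-1}<|j|\le J_n .
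\end{equation}
If it does not, we stop. If it does, we take the operator $\mathbb L_n$ of Proposition \ref{prop:inverse} at $(U_n,\eta_n)$ and put
$$\hat U_n=\mathbb L_n^{-1}F(U_n),\qquad U_{n+1}=U_n-\mathsf S_n\operatorname{Re}\hat U_n .$$

\begin{lem}\label{lem:NM}
As long as the tests are passed, the iteration is well defined, and
\begin{equation}\label{ind}
\|F(U_n)\|_0\le K_n^{-100d},\qquad\nn_{k_1}(U_n)\le K_n^{12d},\qquad\|U_n-U_{n-1}\|_{5d}\le K_{n-1}^{-92d}\quad(n\ge1).
\end{equation}
Moreover $\|F(U_n)\|_{3d}\le2K_n^{-97d}$, and $(\nu_n,\beta_n,\eta_{n-1})$ is non-resonant for $n\ge1$. If all the tests are passed, then $U_n$ converges in $C^\infty$ to a zero of $F$.
\end{lem}

\begin{proof}
For $n=0$, \eqref{ind} follows from Proposition \ref{prop:approx}. Assume it up to the index $n$. Then
$$\|U_n-U_0\|_{5d}\le2K_0^{-92d}\le\e_0^{M_0},\qquad|\nu_n-\nu_i|+|\beta_n-\beta_i|\le\eta_i\quad(i\le n).$$
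For $|j|\le J_i$ we have $|j|\eta_i\le\gamma|j|^{-3/2}$. So the $i$-th test implies the inequality in \eqref{NR} for $(\nu_n,\beta_n)$, for any $\eta$, in the range $J_{i-1}<|j|\le J_i$. For $|j|>J_i$ and $\eta=\eta_i$, the imaginary part alone gives \eqref{NR}. Hence $(\nu_n,\beta_n,\eta_{n-1})$ is non-resonant, and so is $(\nu_n,\beta_n,\eta_n)$ if the $n$-th test is passed.

Write $K=K_n$. By \eqref{tame}, $\|F(U_n)\|_{k_1-d}\le K^{12d+1}$. Splitting the frequencies at $K$ gives $\|F(U_n)\|_{3d}\le2K^{-97d}$. If the $n$-th test is passed, \eqref{L1} yields
$$\|\hat U_n\|_d\le K^{-96d},\qquad\|\hat U_n\|_{k_1-2d}\le K^{12d+1}.$$
Therefore
$$\|\mathsf S_n\hat U_n\|_{5d}\le K^{-92d},\qquad\|\mathsf S_n\hat U_n\|_{k_1}\le K^{14d+1},\qquad\|(1-\mathsf S_n)\hat U_n\|_d\le K^{-200d}.$$
Since $K_{n+1}^{12d}=K^{15d}$, the last two bounds in \eqref{ind} hold at the index $n+1$. As $F(U_n)$ and $F'(U_n)$ are real, Taylor's formula gives
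$$F(U_{n+1})=\operatorname{Re}\big[(\mathbb L_n-F'(U_n))\hat U_n\big]+F'(U_n)(1-\mathsf S_n)\operatorname{Re}\hat U_n+\mathcal Q_n,\qquad\|\mathcal Q_n\|_0\lesssim\|\hat U_n\|_d^2 .$$
By \eqref{L2},
$$\|F(U_{n+1})\|_0\lesssim K^{-146d}+K^{-200d}+K^{-192d},$$
so $\|F(U_{n+1})\|_0\le K^{-125d}=K_{n+1}^{-100d}$. This closes the induction.

Suppose that all the tests are passed. For any $k\ge k_1$, \eqref{tame} and \eqref{L1} give $\nn_k(U_{n+1})\le C(k,\e_0)K_n^{2d}\,\nn_k(U_n)$. Hence $\nn_k(U_n)\le C'(k,\e_0)K_n^{12d}$ for all $n$. Interpolating between $H^0$ and $H^{2k}$, we get $\|U_{n+1}-U_n\|_k\le C''(k,\e_0)K_n^{-38d}$. The sequence therefore converges in $C^\infty$, and its limit is a zero of $F$.
\end{proof}

\subsection{Measure of the excluded sizes}
Let $I_n\subset I_0$ be the set of $\Lambda$ for which $U_n$ has been constructed.

\begin{lem}\label{lem:lip}
The functions $f=\nu_n-\nu_0$ and $f=\beta_n-\beta_0$ satisfy
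$$|f(\Lambda)-f(\Lambda')|\le|\Lambda-\Lambda'|+\eta_n\qquad\text{for all }\Lambda,\Lambda'\in I_n .$$
\end{lem}

\begin{proof}
We may assume $n\ge1$. Let $\Upsilon$ and $\Upsilon'$ be the values of $U_n-U_0$ at $\Lambda$ and at $\Lambda'$, and let $\Delta=\Upsilon-\Upsilon'$. Both $\Upsilon$ and $\Upsilon'$ are bounded by $2K_0^{-92d}$ in $H^{5d}$. For fixed $\Upsilon'$, the derivative of $F(U_0+\Upsilon')$ with respect to the parameter has $H^{2d}$ norm $\lesssim\e_0^N+\|\Upsilon'\|_{3d}$, by Proposition \ref{prop:approx}. We compare the residuals of $U_n(\Lambda)$ and $U_n(\Lambda')$ and use Taylor's formula at $U_n(\Lambda)$. This gives
$$\|F'(U_n(\Lambda))\Delta\|_{2d}\lesssim K_n^{-97d}+K_0^{-92d}|\Lambda-\Lambda'|+\|\Delta\|_{3d}^2 .$$

By Lemma \ref{lem:NM}, Proposition \ref{prop:inverse} applies at $(U_n(\Lambda),\eta_{n-1})$. From \eqref{L1} and \eqref{L2} we deduce
$$\|\Delta\|_d\lesssim\eta_{n-1}\|\Delta\|_{3d}+K_n^{-97d}+K_0^{-92d}|\Lambda-\Lambda'|+\|\Delta\|_{3d}^2 .$$
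The first term on the right is at most $\eta_{n-1}^2+\|\Delta\|_{3d}^2$, and $\eta_{n-1}^2=K_n^{-80d}$. Also
$$\|\Delta\|_{3d}^2\le\|\Delta\|_d\|\Delta\|_{5d}\le4K_0^{-92d}\|\Delta\|_d,$$
so this term can be absorbed. Hence
$$\|\Delta\|_d\lesssim K_n^{-80d}+K_0^{-92d}|\Lambda-\Lambda'| .$$
For both choices of $f$ we have $|f(\Lambda)-f(\Lambda')|\lesssim\|\Delta\|_d+|\Lambda-\Lambda'|\,\|\Upsilon'\|_d$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each $j\ne0$ occurs in exactly one test, say the $n$-th, and then $\eta_n\le\gamma|j|^{-5/2}$. Fix $j$ and $\epsilon$. By \eqref{slope} and Lemma \ref{lem:lip}, the function $f=j\nu_n-\epsilon\beta_n$ satisfies on $I_n$
$$|f|\le C|j|\nu_*,\qquad|f(\Lambda)-f(\Lambda')|\ge c|j|\nu_*|\Lambda-\Lambda'|-2\gamma|j|^{-3/2}.$$
So at most $C|j|\nu_*$ values of $l$ can violate \eqref{test}. For each of them, the violating parameters lie in an interval of length at most $C\gamma|j|^{-5/2}/\nu_*$. Together with $I\setminus I_0$, all these intervals have total measure at most
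$$18\gamma+C\gamma\sum_{j\ne0}|j|^{-3/2}\le C\e_0^m .$$
In the variable $\e=e^{-\Lambda}$ this measure is $O(\e_0^{m+1})$. Summing over consecutive intervals $I$ gives the required bound on the complement of $\mathcal E$.

For the remaining values of $\Lambda$, all the tests are passed. Lemma \ref{lem:NM} gives a smooth periodic solution $u$ of \eqref{RE} with $\|u-u_0\|_{5d}\le\e_0^2$. Proposition \ref{prop:reduced} and Lemma \ref{lem:contour} turn it into a periodic patch, with $X(t)=X(s(t),\Lambda)$.

Statement (1) holds because $b\det D\Xi=1$, while $r$ and $Z-z$ are $O(\sigma)$ in $C^2$. By \eqref{kappa},
$$\dot y_1=\e\kappa=\frac{\e^2}\pi\,\partial_{y_2}(W\circ\Xi)\,(1+O(\sigma)),$$
which is \eqref{law}. The other statements are contained in Lemma \ref{lem:path}.

Finally, the solution of \eqref{LV} solves \eqref{LE}. Indeed, $\partial_tv+v\cdot\nabla v$ is curl-free. It has no circulation around an island, since near the island $v$ is irrotational with zero circulation. It is therefore a gradient.
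\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:lakes} and \ref{cor:3D}]
In case (1) of Corollary \ref{cor:lakes}, every component of $\partial\U$ is a regular contour of any level $h<\min b$. In cases (2) and (3), Sard's theorem gives a regular value $h$ strictly between $\inf b$ and $\sup b$ and different from the limit of $b$ on the shore or at infinity. The set $\{b=h\}$ is then compact and nonempty, and its components are regular contours.

For Corollary \ref{cor:3D}, the meridian section with $b=r$ is a bounded lake, and its boundary points off the axis are wall points. If $h$ is a regular value of $r$ on the wall, every boundary curve of $\U\cap\{r>h\}$ is a regular contour. Off the axis, \eqref{LE} is the axisymmetric Euler system without swirl. The three-dimensional velocity is square integrable, so its divergence and its curl belong to $H^{-1}$ and have no part supported on the axis, which has zero capacity. Near the axis the flow is thus harmonic and irrotational, and the Euler equations hold there as well.
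\end{proof}

\appendix
\section{Back to the Green function}\label{app}

We prove Proposition \ref{prop:green}.

\subsection{The Green operator}
In a bounded lake, consider the smooth functions which vanish near the unbounded component of $\R^2\setminus\U$ and are constant near each bounded component. Complete this space for the norm $(\int_\U|\nabla\varphi|^2/b)^{1/2}$. Since $b$ is bounded, Poincar\'e's inequality holds. The Lax--Milgram lemma then defines a symmetric operator $\mathcal G$ on $L^2(\U)$ with $L_b\mathcal G=\mathrm{Id}$.

In the plane, let $b_\infty$ be the value of $b$ near infinity. Choose a smooth function $\psi_0$ equal to $-\frac{b_\infty}{2\pi}\log|x|$ for large $|x|$. Then $\omega_0=L_b\psi_0$ is a test function with integral $1$, and we set $\mathcal G\omega_0=\psi_0$. For a test function $f$ with zero integral, let $\mathcal Gf$ be the solution in $\dot H^1$, normalized by $\int\omega_0\,\mathcal Gf=\int\psi_0f$. This defines a symmetric operator.

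In both cases $\mathcal G:C_c^\infty(\U)\to C^\infty(\U)$ is continuous. By symmetry, $\mathcal GL_b=\mathrm{Id}$ on test functions. Let $G$ be the kernel of $\mathcal G$.

\subsection{The interior expansion}
We use Hadamard's parametrix \cite{Had}. With $q=\sqrt b\,\Delta(b^{-1/2})$, we have $L_b(\sqrt b\,\varphi)=b^{-1/2}(-\Delta+q)\varphi$. For $x$ near $y$, define $a_0=1$ and
$$a_k(x,y)=\frac1{4k}\int_0^1t^{k-1}\big[(-\Delta+q)a_{k-1}(\cdot,y)\big]\big(y+t(x-y)\big)\,dt .$$
Then $4k\big((x-y)\cdot\nabla_xa_k+ka_k\big)=(-\Delta_x+q)a_{k-1}$. By Borel's lemma, there is a smooth function $\tilde A=1+|x-y|^2B(x,y)$, with $B$ smooth, which has the asymptotic expansion $\sum_ka_k|x-y|^{2k}$ on the diagonal. By construction, $(-\Delta_x+q)\tilde A$ vanishes to infinite order on the diagonal, and $(x-y)\cdot\nabla_x\tilde A/|x-y|^2$ is smooth.

Let $\mathsf E$ be the kernel $-\frac1{2\pi}\sqrt{b(x)b(y)}\,\tilde A\log|x-y|$, cut off to a proper neighborhood of the diagonal. Then $L_b\mathsf E=\mathrm{Id}+\mathsf R$, where $\mathsf R$ has a smooth and properly supported kernel. Hence $\mathsf E=\mathcal G+\mathcal G\mathsf R$, and $\mathcal G\mathsf R$ has a smooth kernel. Since $G$ is symmetric, we may symmetrize the amplitude, which gives $A$ and $S$. The function $A$ depends only on $b$. Carrying out its construction after extending $b$ across the wall makes it smooth up to the wall.

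\subsection{Estimates near a wall point}
Let $\U_1\subset\U$ be a small smooth domain which coincides with $\U$ near the wall point. Let $\U_2\supset\overline{\U_1}$ be a slightly larger smooth domain, on which $b$ is extended. Let $\mathcal G_i$ be the Dirichlet Green operator of $\U_i$. Its kernel is $G_i=-\frac1{2\pi}A\log|x-y|+S_i$ by the previous subsection.

Let $\U_0\subset\U_1$ be a smaller half-neighborhood of the wall point. For $f\in L^2(\U_0)$, the function $(\mathcal G-\mathcal G_1)f$ solves the homogeneous equation in $\U_1$ and is constant on the wall. By boundary regularity, $\mathcal G-\mathcal G_1$ maps $L^2(\U_0)$ into every $H^k(\U_0)$. Since it is symmetric, its kernel is smooth up to the wall in both variables. It is thus enough to study $S_1=S_2+\mathfrak h$, where $\mathfrak h=G_1-G_2$.

Let $y\in\U_1$ lie at a small distance $\delta$ from the wall, and let $y^*$ be its mirror image. For $x\in\partial\U_1$, we have $|x-y|\ge\delta$ and $|x-y^*|=(1+O(\delta))|x-y|$. Therefore, on $\partial\U_1$,
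$$\mathfrak h(x,y)+G_2(x,y^*)=G_2(x,y^*)-G_2(x,y)=O(\delta|\log\delta|).$$
The left side solves the homogeneous equation in $x\in\U_1$. By the maximum principle, the same bound holds in all of $\U_1$.

We draw two conclusions. First, $\mathfrak h=\frac{b(x_0)}{2\pi}\log\delta(x_0)+O(1)$ when $x$ and $y$ lie within $\delta(x_0)/2$ of a point $x_0$. The function $\mathfrak h$ solves the elliptic equation $(L_{b,x}+L_{b,y})\mathfrak h=0$ in four variables. Interior estimates give $|\nabla^k\mathfrak h|\le C_k\delta(x_0)^{-k}$ for $k\ge1$ on a smaller ball, which is the first bound of the proposition. Second, taking $x=y$, we get
$$S_1(y,y)-\frac{b(y)}{2\pi}\log(2\delta)=O(\delta|\log\delta|).$$
The derivatives of order $k$ of the left side are $O(\delta^{-k})$ for all $k$. By interpolation on discs of radius $\delta/8$, they are in fact $O(\delta^{\frac12-k})$. This is the second bound, up to a smooth function. The compactness of $\Gamma$ completes the proof. \qed

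\end{document}
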